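\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{Cr}[Th]{Corollary}
\newcommand{\cF}{\mathcal F}\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}\newcommand{\cJ}{\mathcal J}
\newcommand{\bA}{\mathbf A}\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}\newcommand{\bI}{\mathbf I}
\newcommand{\bK}{\mathbf K}\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}\newcommand{\bX}{\mathbf X}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Syl}{\operatorname{Syl}}\newcommand{\Id}{\operatorname{Id}}
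\newcommand{\nsg}{\trianglelefteq}\newcommand{\til}{\widetilde}
\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1: }}

\begin{document}

\title{Realizability of fusion systems of blocks of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Oliver and Ruiz on fusion systems of finite simple
groups from principal blocks to all blocks of quasisimple groups. We then
prove, for every prime $p$, that the fusion system of any $p$-block of any
finite group is the fusion system of a finite group. The proofs use the
classification of finite simple groups.
\end{abstract}

\maketitle

A $p$-block $b$ of a finite group $G$ has a saturated fusion system $\cF(b)$
over a defect group, which records conjugacy among its Brauer pairs. For the
principal block, this is the fusion system $\cF_S(G)$ of $G$ over a Sylow
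$p$-subgroup. Systems of the form $\cF_S(G)$ are called \emph{realizable},
and all other saturated systems \emph{exotic}.

Oliver and Ruiz \cite[Theorem A]{OR} determined the simple fusion systems
that arise from principal blocks of finite simple groups. These are
realizable, apart from one family, for $p\ge5$, found with index prime to $p$
inside the fusion systems of classical groups. For each member $\cC$ of this
family, they also found the smallest realizable extension $\cC^+$ of index
prime to $p$. Our first theorem covers all blocks.

\begin{Th}\label{ThA}
Let $b$ be a $p$-block of a finite quasisimple group $L$, and let $\cC$ be a
component of $\cF(b)$. Then either
\begin{enumerate}[\rm(a)]
\item $\cC/Z(\cC)$ is the fusion system of a finite simple group; or
\item $p\ge5$, $L/Z(L)$ is a classical group over $\F_q$ with
$q\not\equiv0,\pm1\pmod p$, and $\cC$ is one of the exotic simple systems of
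\cite[Theorem A(c)]{OR}.
\end{enumerate}
In case \textup{(b)}, $\cF(b)$ contains $\cC^+$.
\end{Th}

If a block $B$ covers a block $b$ of a normal subgroup, then $\cF(B)$ need
not contain $\cF(b)$: a part of index prime to $p$ can be lost. The systems
in (b) are therefore natural candidates for exotic block fusion systems. We
show that $\cC^+$ is never lost, and this leads to our main result.

\begin{Th}\label{ThB}
For every prime $p$, the fusion system of every $p$-block of every finite
group is realizable.
\end{Th}

\begin{Cr}\label{CrC}
\textup{(a)} An extension of index prime to $p$ of a system $\cC$ as in
Theorem \ref{ThA}\textup{(b)} is the fusion system of a block if and only if
it contains $\cC^+$.

\textup{(b)} All generalized block fusion systems, in the sense of Kessar and
Stancu \cite{KS}, are realizable.
\end{Cr}

Theorem \ref{ThB} settles the problem posed in \cite[\S\,IV.7.1]{AKO} and
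\cite[\S\,9.4]{Craven}, and Corollary \ref{CrC}(b) is Conjecture 1.4 of
\cite{Se2}. These results depend on the classification of finite simple
groups. For the sporadic groups and exceptional covering groups, we also take
the defects of blocks from the published character tables.

Earlier work on the problem goes in two directions. Particular exotic systems
were shown not to come from blocks by Kessar \cite{Ke}, Kessar and Stancu
\cite{KS}, Craven \cite{Craven}, Serwene \cite{Se1,Se3}, and Liao and Liu
\cite{LL}. In the other direction, Brou\'e \cite{Br} described the fusion
systems of blocks of general linear and unitary groups, Fong and Srinivasan
\cite{FS} studied Brauer pairs in other classical groups, and Cabanes
\cite{Ca} proved realizability for unipotent blocks when $p\ge7$. The last
result was extended to generalized block fusion systems in \cite{Se2}.

The proof rests on the realizability criterion of Broto, M{\o}ller, Oliver
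and Ruiz \cite{BMOR}. Henke and Lynd \cite{HL} showed how to apply that
criterion to one component at a time, and we follow their idea. Two further
tools are developed here.
\begin{itemize}
\item A bilinear form on cocharacters lets us label Brauer pairs of a
reductive group by elements of the group itself, as Brou\'e did for $GL_n$.
From a label we construct a subgroup that controls the fusion of the block up
to index prime to $p$ (Proposition \ref{p:main}). It is modelled on the
subgroup used for good primes by Cabanes and Enguehard \cite{CE94}, but the
argument also works at bad primes.
\item The Gelfand--Graev module singles out a simple module in certain blocks
with cyclic defect group (Lemma \ref{l:rank1}). This is what keeps $\cC^+$
from being lost.
\end{itemize}

Section \ref{s:defs} collects background, Section \ref{s:normal} treats
normal subgroups, and Section \ref{s:pol} treats reductive groups. We go
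through the quasisimple groups in Section \ref{s:qs}, and finish the proofs
in Section \ref{s:real}.

\textbf{Notation: } Blocks are primitive central idempotents over an
algebraically closed field $k$ of characteristic $p$. Given a maximal Brauer
pair $(D,e_D)$ and $Q\le D$, we write $e_Q$ for the block with
$(Q,e_Q)\le(D,e_D)$, and similarly for other letters. Algebraic groups are in
boldface. If $\bX$ is stable under a Frobenius map $F$, then $X=\bX^F$. As
usual, $SL_n^+=SL_n$ and $SL_n^-=SU_n$.

\section{Definitions and earlier results}\label{s:defs}

We refer to \cite{AKO} for fusion systems and Brauer pairs, and to \cite{Li}
for block theory. Recall that $e_Q$ has defect group $Z(Q)$ when $Q$ is
centric, and that $N_G(D,e_D)/DC_G(D)$ is a $p'$-group.

A \emph{component} of a saturated fusion system $\cF$ over $S$ is a subnormal
quasisimple subsystem $\cC$. We call $\cC/Z(\cC)$ a \emph{factor} of $\cF$.
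The following facts can be found in \cite{As} and \cite[\S\,4]{BMOR}.
\begin{itemize}
\item Each factor is a system over a nonabelian group.
\item If $\cE\nsg\cF$ is over $T$, then the components of $\cE$ are components
of $\cF$, and every other component of $\cF$ is over a subgroup of $C_S(T)$.
So subsystems of index prime to $p$ have the same components as $\cF$.
\item Dividing $\cF$ by a central subgroup does not change its factors. Hence
dividing a group by a central subgroup does not change the factors of its
blocks.
\item The central product $F^*(\cF)$ of $O_p(\cF)$ and the components is
normal in $\cF$, and is over a subgroup that contains its centralizer in $S$.
\end{itemize}

Let $G(m,r,w)$ be the group of monomial $w\times w$ matrices whose nonzero
entries are $m$-th roots of unity with product of order dividing $m/r$. The
next statement combines \cite[Proposition 4.9]{BMOR} with \cite[Proposition
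4.5, Theorem 4.8 and its proof]{OR}.

\begin{Thm}\label{t:OR}
Each factor $\cC$ of the fusion system of a finite group is a factor of the
fusion system of one of its composition factors $K$. Either $\cC$ is the
fusion system of a finite simple group, or $p\ge5$, $K$ is classical over
$\F_q$ with $q\not\equiv0,\pm1\pmod p$, and $\cC=O^{p'}(\cF_T(K))$ is exotic.
In the second case the following hold.
\begin{enumerate}[\rm(a)]
\item There is a centric, weakly closed subgroup
$A=A_1\times\dots\times A_w\le T$ with $\Aut_\cC(A)=G(m,m,w)$, where $w\ge p$
and $3\le m\mid(p-1)$. The $A_i$ are cyclic of order $(q^{p-1}-1)_p$, and
move independent, pairwise orthogonal, $m$-dimensional subspaces of the
natural module.
\item Among the saturated systems $\cE$ over $T$ with $O^{p'}(\cE)=\cC$, the
realizable ones are those containing a certain system $\cC^+$. Also,
$\cE=\cC^+$ if $\Aut_\cE(A)=G(m,\gcd(2,m),w)$.
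\end{enumerate}
\end{Thm}

In the second case, $|T|\ge p^{p+1}$ and $K$ has absolute rank at least $2p$.

\begin{Thm}[{\cite[Theorem A, Corollaries B and D]{BMOR}}]\label{t:BMOR}
A saturated fusion system is realizable if it has a realizable normal
subsystem containing all of its components. It is also realizable if all of
its factors are realizable.
\end{Thm}

Call a $p$-group $D$ \emph{small} if it is abelian, or $|D|\le p^3$, or $p=2$
and $D$ has order at most $2^9$ or sectional rank at most $4$.

\begin{Prop}\label{p:small}
If $b$ has small defect group, then all factors of $\cF(b)$ are realizable.
\end{Prop}

\begin{proof}
For $p=2$, see \cite{AOV} and \cite{Ol}. For odd $p$, a system with a
component is over $p^{1+2}_+$, since metacyclic groups are normal in every
saturated system over them \cite{Sta}. By \cite{RV}, an exotic component
occurs only in three systems with $p=7$. These are not fusion systems of
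blocks \cite{KS}.
\end{proof}

A group $G$ has \emph{characteristic $p$} if $C_G(O_p(G))\le O_p(G)$.

\begin{Lem}\label{l:charp}
Let $b$ be a block of $G$ with defect group $D$. Assume there are a
$p'$-subgroup $Z\le Z(G)$ and a subgroup $Z_0\le Z(D)$ such that $C_G(Z_0)/Z$
has characteristic $p$. Then $D\in\Syl_p(G)$ and $\cF(b)=\cF_D(G)$.
\end{Lem}

\begin{proof}
For $Z_0\le Q\le D$, the group $C_G(Q)/Z$ has characteristic $p$. So the
blocks of $C_G(Q)$ lie in $kZ$, have maximal defect, and are fixed by
$N_G(Q)$. Taking $Q=D$ shows that $D$ is Sylow in $N_G(D)$, hence in $G$. Now
apply Alperin's fusion theorem.
\end{proof}

The last lemma of this section is needed only for $F_4(q)$ at $p=3$.

\begin{Lem}\label{l:glue}
Let $\cF_1$ and $\cF_2$ be saturated systems over $D$. Let $A\nsg D$ be
abelian, centric and weakly closed in both, with the same automizer $W$. Let
$Z\le Z(D)$ be elementary abelian with $C_{\cF_1}(Z)=C_{\cF_2}(Z)=\cE$.
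Assume that each elementary abelian subgroup of $D$ is $\cE$-conjugate into
$A$, and that $H^1(C_W(Z);A)=0$. Then $\cF_1=\cF_2$.
\end{Lem}

\begin{proof}
Let $N_i$ be a model for $N_{\cF_i}(A)$. Both are extensions of $A$ by $W$,
and their classes agree on the Sylow subgroup $D/A$. So some isomorphism
$N_1\to N_2$ is the identity on $A$ and on $W$. By uniqueness of models for
$N_\cE(A)$, some isomorphism $C_{N_1}(Z)\to C_{N_2}(Z)$ is the identity on
$D$. On $C_{N_1}(Z)$, these two maps differ by a cocycle, hence by
conjugation by an element of $A$. Thus $N_{\cF_1}(A)=N_{\cF_2}(A)$.

Let $P$ be $\cF_i$-centric and $\varphi\in\Aut_{\cF_i}(P)$, and set
$Z'=\varphi(Z)\le Z(P)$. As $A$ is weakly closed, the fully centralized
$\cE$-conjugates of $Z'$ lie in $A$. So some $\psi\colon C_D(Z')\to D$ in
$\cE$ sends $Z'$ into $A$. The inverse of $\psi\varphi|_Z$ extends to
$\chi\colon C_D(\psi(Z'))\to D$ in $\cF_i$. Then $\chi$ lies in
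$N_{\cF_i}(A)$, and $\chi\psi\varphi$ lies in $\cE$. Hence
$\cF_i=\gen{\cE,N_{\cF_i}(A)}$.
\end{proof}

\section{Blocks and normal subgroups}\label{s:normal}

We now compare the fusion system of a block with those of the blocks it
covers. The possible loss of fusion is measured by a pairing familiar from
Clifford theory.

\begin{Lem}\label{l:pair}
Let $M\le C$ be normal subgroups of a finite group $\Gamma$, and let $f$ be a
block of $M$ with just one irreducible Brauer character $\varphi$. Assume
that $\Delta\le\Gamma$ fixes $f$ and that $[\Delta,C]\le M$. Then
$u\in\Delta$ fixes every block of $C$ covering $f$ if either
\textup{(a)} $u\in O^{p'}(\Delta)$, or \textup{(b)} some extension of
$\varphi$ to $M\gen u$ is fixed by the stabilizer $C_\varphi$.
\end{Lem}

\begin{proof}
Let $P$ be a projective representation of $\Gamma_\varphi$ associated to
$\varphi$, with factor set inflated from $\Gamma_\varphi/M$. The equation
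\[ P(u)P(c)P(u)^{-1}=\omega_u(c)P(ucu^{-1})\qquad(u\in\Delta,\ c\in C_\varphi) \]
defines a homomorphism $u\mapsto\omega_u$ from $\Delta$ to the $p'$-group of
linear characters $C_\varphi\to k^\times$. Each simple $kC$-module over
$\varphi$ is induced from some $P\otimes P'$, where $P'$ is a projective
representation of $C_\varphi/M$. So $u$ fixes all of these modules when
$\omega_u=1$. This holds in case (a). In case (b), it follows on taking for
$P|_{M\gen u}$ the given extension.
\end{proof}

For the next two results, let $N\nsg G$, let $B$ be a block of $G$ with
maximal pair $(S,E_S)$, and set $T=S\cap N$. Choose a block $f_T$ of $C_N(T)$
covered by $E_T$. Then $(T,f_T)$ belongs to a block $b$ of $N$ covered by
$B$. It is a maximal pair, since these blocks have defect groups of order
$|T|$.

\begin{Prop}\label{p:normal}
The block $E_Q$ covers $f_Q$ for each $Q\le T$, and
$O^{p'}(\cF(b))\nsg\cF(B)$.
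\end{Prop}

\begin{proof}
If $Q\nsg R\le T$, then $\Br_R(E_Qf_Q)E_Rf_R=E_Rf_R$. The first claim follows
by downward induction. Set $\cF=\cF(B)$ and $\cE=\cF(b)$.

\step1 Let $c_g\colon Q\to Q'$ be an isomorphism in $\cF$ between subgroups
of $T$. Both ${}^gf_Q$ and $f_{Q'}$ are covered by $E_{Q'}$, so after
multiplying $g$ by an element of $C_G(Q')$, we can assume they are equal.
Then $g$ fixes $b$, so $g=g_0n$ with $g_0\in N_G(T,f_T)$ and $n\in N$. Here
$c_n|_Q$ lies in $\cE$, and $c_{g_0}\in\Aut(\cE)$.

\step2 If $Q$ is $\cE$-centric, then $f_Q$ has central defect group, and hence
one irreducible Brauer character. By Lemma \ref{l:pair}(a),
$O^{p'}(N_N(Q,f_Q))$ fixes $E_Q$. So the subsystem $O^{p'}_*(\cE)$ generated
by the groups $O^{p'}(\Aut_\cE(Q))$ lies in $\cF$; centric $Q$ suffice here by
\cite[Lemma 2.7(a)]{OR}.

\step3 Let $C$ be the stabilizer of $f_T$ in $C_G(T)$, and let $E^0$ be the
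Fong--Reynolds correspondent of $E_T$ in $C$. Then $(T,E^0)$ is a Brauer pair
of $NC$. Include it in a maximal pair, with fusion system $\cF_0$ over $S_0$.
By Steps 1 and 2 for $NC$, the full subcategory $\cF_0|_T$ lies between
$O^{p'}_*(\cE)$ and $\cE$. In particular, $S_0$ acts on $T$ by inner
automorphisms, so $S_0=TC_{S_0}(T)$. The saturation axioms therefore pass
from $\cF_0$ to $\cF_0|_T$, and so $\cF_0|_T\ge O^{p'}(\cE)$.

Each automorphism of $T$ in $\cF_0$ is induced by an element of $N$ that
fixes $E^0$, and hence $E_T$. Since $O^{p'}(\cE)$ is generated by
$O^{p'}_*(\cE)$ and automorphisms of $T$, we get $O^{p'}(\cE)\le\cF$.

\step4 The subgroup $T$ is strongly closed in $\cF$. By Step 1, each morphism
of $\cF|_T$ is a morphism of $O^{p'}(\cE)$ followed by an automorphism of that
system. So $O^{p'}(\cE)$ is weakly normal in $\cF$ by \cite[Proposition
I.6.4]{AKO}. By Craven's theorem \cite{Cr-normal}, $O^{p'}$ of a weakly
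normal subsystem is normal.
\end{proof}

We say that a component \emph{lies in} $N$ if it is over a subgroup of $N$.

\begin{Lem}\label{l:comp}
\textup{(a)} The components of $\cF(b)$ are the components of $\cF(B)$ that
lie in $N$. All other components of $\cF(B)$ lie in $C_S(T)$.

\textup{(b)} If $N\le K\nsg G$ and $K/N$ is solvable, then each component of
$\cF(B)$ that lies in $K$ lies in $N$.

\textup{(c)} If $G$ is a central product, then each component of $\cF(B)$
lies in one of the central factors.
\end{Lem}

\begin{proof}
Point (a) follows from Proposition \ref{p:normal}. It implies (c), because
$S$ is then the product of its intersections with the central factors. For
(b), we can assume $K/N$ is abelian. Suppose a component $\cC$ over $P\le K$
does not lie in $N$. Then $P\cap N$ is central in $P$ and strongly closed in
$\cC$, hence normal in $\cC$, hence contained in $Z(\cC)$. This makes
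$P/Z(\cC)$ abelian, a contradiction.
\end{proof}

Write $\bI(V)$ for the simply connected linear, unitary, symplectic or
orthogonal group with natural module $V$. We regard $\bI(V')$ as a subgroup
when $V'$ is an orthogonal summand of $V$ (a direct summand, in the linear
case). Odd-dimensional orthogonal groups are taken in odd characteristic
only.

\begin{Lem}\label{l:support}
Let $G$ be one of the following:
\begin{enumerate}[\rm(i)]
\item $\Sigma_n$, or a double cover of it if $p$ is odd, acting on
$V=\{1,\dots,n\}$;
\item $I(V)$ over $\F_q$, where $p\nmid2q$, and $p\nmid(q-\varepsilon)$ if
$G=SL_n^\varepsilon(q)$.
\end{enumerate}
Let $b$ be a block with maximal pair $(D,e_D)$. Let $V_0$ be the fixed set of
$D$, and let $V_+$ be its complement, respectively $[V,D]$. Let $G_+$ be the
preimage of $\operatorname{Sym}(V_+)$, respectively $I(V_+)$.

Then $V_0$ is also the fixed set of $Z(D)$. There is a block $b_+$ of $G_+$
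with maximal pair $(D,e_D^+)$ such that $\cF(b_+)$ and $\cF(b)$ have the same
components, and $e_Q$ covers $e_Q^+$ for $Z(D)\le Q\le D$.
\end{Lem}

\begin{proof}
Let $V'$ be the fixed set of $Z(D)$. If $D$ acts nontrivially on $V'$, choose
a $p$-element $y\in G$ that acts on $V'$ as a nontrivial central element of
$D|_{V'}$, and trivially on the complement. Then
$y\in O_p(Z(C_G(D)))=Z(D)$, which is impossible. So $V'=V_0$.

Thus $N=N_G(V_0)$ contains $N_G(Q)$ whenever $Z(D)\le Q\le D$. The pairs
$(Q,e_Q)$ for these $Q$ belong to one block of $N$, whose fusion system is
$\cF(b)$ by Alperin's theorem. Apply Proposition \ref{p:normal} and Lemma
\ref{l:comp}(a) to $D\le G_+\nsg N$.
\end{proof}

\section{Blocks of polarized reductive groups}\label{s:pol}

In this section, $\bG$ is connected reductive, and $F$ is the Frobenius map
of an $\F_q$-structure with $p\nmid q$. We write $X(\bT)$ and $Y(\bT)$ for the
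character and cocharacter lattices of a torus.

\begin{Defi}
An \emph{invariant form} on $\bG$ is a family of symmetric bilinear forms
$\beta$ on the $\Z[1/p]$-modules $Y(\bT)[1/p]$, for all maximal tori $\bT$,
which is preserved by conjugation and satisfies
$\beta(Fy,Fy')=q^2\beta(y,y')$. It is a \emph{polarization} if
\begin{enumerate}[\rm(P1)]
\item $\beta$ is perfect;
\item $\frac12\beta(\alpha^\vee,\alpha^\vee)$ is a power of $p$ for each root
$\alpha$; and
\item centralizers in $\bG$ of semisimple $p'$-elements are connected.
\end{enumerate}
\end{Defi}

Invariance under reflections gives
$\beta(\alpha^\vee,y)=\frac12\beta(\alpha^\vee,\alpha^\vee)\alpha(y)$. An
invariant form restricts to each $F$-stable connected reductive subgroup. By
Steinberg's theorem, (P3) holds if $[\bG,\bG]$ is simply connected.

\begin{Ex}\label{ex:pol}\rm
(a) Let $\bG$ be simple, simply connected and simply laced, with root lattice
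$\Lambda$. The lattice
$\{(a,b)\in\Lambda^*\oplus\Lambda^*\mid a-b\in\Lambda\}$ is unimodular for the
form $(a,a')-(b,b')$, and diagram automorphisms act on it diagonally. With
coroots $(\alpha,0)$, it is the cocharacter lattice of a polarized group
$\til\bG$ with derived subgroup $\bG$.

(b) A simply connected group of type $B_n$, $C_n$ or $F_4$ is polarized when
$p=2$, and $G_2$ is polarized when $p=3$. Use the invariant form for which
short coroots have norm $2$.

(c) The standard form on $Y=\Z^n$ is an invariant form on $Sp_{2n}$. It
polarizes each Levi subgroup that is a product of general linear groups.
\end{Ex}

\begin{Lem}\label{l:pol}
Let $Q$ be a finite $p$-group of algebraic automorphisms of $\bG$ that commute
with $F$ and preserve a polarization $\beta$. Then $C_\bG(Q)/C_\bG^\circ(Q)$
is a $p$-group, and $\beta$ polarizes $C_\bG^\circ(Q)$.
\end{Lem}

\begin{proof}
By induction, we can assume $Q=\gen x$ has order $p$. We use the standard
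description of the fixed points of a semisimple automorphism \cite[\S\,8]{St},
\cite[\S\,1]{DM}. The exponent of the component group divides the order of
the automorphism. For a suitable $x$-stable maximal torus $\bT$, the group
$C_\bG^\circ(x)$ has cocharacter lattice $Y(\bT)^x$. This becomes an
orthogonal summand when $p$ is inverted, so (P1) holds.

Each coroot of $C_\bG^\circ(x)$ is $c$ times the sum of an $x$-orbit
$\mathcal O$ of coroots $\alpha^\vee$, where $c=1$ or $c=p=2$. Its norm is
$c|\mathcal O|\beta(\alpha^\vee,\alpha^\vee)$, so (P2) holds.

For a semisimple $p'$-element $t\in C_\bG^\circ(x)$, the component group of
its centralizer in $C_\bG^\circ(x)$ is a $p'$-group. It embeds in the
component group of the fixed points of $x$ on the connected group $C_\bG(t)$,
which is a $p$-group. This proves (P3).
\end{proof}

Assume $\bG$ is polarized, and let $\bT$ be an $F$-stable maximal torus. With
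the usual choices, characters of $T$ of order prime to $p$ correspond to the
$F$-fixed $p'$-elements of $X(\bT)\otimes\overline\F_q^\times$. Under $\beta$,
these become the $p'$-elements $t\in\bT$ with $F(t)=t^{q^2}$. We call
semisimple $p'$-elements satisfying this equation \emph{labels}.

By (P2), the character with label $t$ kills the coroot $\alpha^\vee$ exactly
when $\alpha(t)=1$. So by (P3), the corresponding element $s$ of the dual
group has connected centralizer, dual to $C_\bG(t)$. Labels that are
conjugate in $\bG$ are conjugate in $G$, by (P3) and Lang's theorem. Hence
the $G$-classes of labels index the Lusztig series $\cE(G,t)$ of
$p'$-elements, and the Brou\'e--Michel idempotents $e_t^G$. A block \emph{has
label} $t$ if it is a summand of $e_t^G$; it then contains a member of
$\cE(G,t)$ \cite[Theorem 9.12]{CE}. We need two known results, restated in
these terms.

\smallskip\noindent\textbf{(J)} Jordan decomposition is a bijection
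$\chi\mapsto\lambda$ from $\cE(G,t)$ to the unipotent characters of $C_G(t)$,
with $|G|_p/\chi(1)_p=|C_G(t)|_p/\lambda(1)_p$. It commutes with algebraic
automorphisms that commute with $F$ and fix $\beta$ and $t$.

For connected center, equivariance is \cite[Theorem 3.1]{CS}. In general,
restrict from the regular embedding $(\bG\times\bT_0)/Z(\bG)$, where $\bT_0$
is the abstract Cartan torus. Automorphisms extend to this group, and
restriction is bijective on series because $s$ has connected centralizer.

\smallskip\noindent\textbf{(B)} Let $x$ be an automorphism as in Lemma
\ref{l:pol}, and set $\bG_x=C^\circ_\bG(x)$. If $\sigma$ is an $x$-stable sum
of distinct idempotents $e_t^G$, then $\Br_x(\sigma)$ is the sum of the
$e_{t}^{G_x}$ over those classes of labels $t\in\bG_x$ for which $e_t^G$
occurs in $\sigma$.

This is \cite[Theorem 4.14]{BDR} for $\bG\rtimes\gen x$. The map on series
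used there replaces a $p'$-character of a maximal torus $\bS\le\bG_x$ by its
$x$-invariant $p'$-extension to $C_G(\bS)$, and this has the same label.

\smallskip
Let $\bA$ be a simple factor of an $F$-stable reductive group, and let $F^d$
be the least power of $F$ stabilizing it. We call $\bA$ \emph{linear} if
$\bA^{F^d}$ has type $A_n^\varepsilon(q^d)$ with $q^d\equiv\varepsilon\pmod p$,
where both signs are allowed if $n=1$. A product of linear factors yields
only linear factors when one passes to an $F$-stable Levi subgroup, or, for
odd $p$, to the connected centralizer of a $p$-automorphism commuting with
$F$. Indeed, in the second case one gets diagonal subgroups and their Levi
subgroups.

\begin{Prop}\label{p:main}
Assume $[\bG,\bG]$ is simple and simply connected. Let $b$ be a block of $G$
with maximal pair $(D,e_D)$, and let $\beta$ be an invariant form on $\bG$
that polarizes $C^\circ_\bG(Z(D))$. For $Z(D)\le Q\le D$, set
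$\bM_Q=C^\circ_\bG(Q)$. Let $t\in\bM_D$ be a label of a block of $M_D$ covered
by $e_D$, and set
\[ \bH=C_\bG(t),\quad \bH_Q=C_{\bM_Q}(t),\quad \bK_Q=[\bH_Q,\bH_Q],\quad
\bK=\bK_D,\quad J=C_H(\bK). \]
\begin{enumerate}[\rm(a)]
\item Each $e_Q$ covers a block $f_Q$ of $M_Q$ with label $t$.
\item If $Q$ is $\cF(b)$-centric, then $\bK_Q$ has no linear factor.
\item If $p\ge5$, then $\bK$ is normalized by a maximal torus of $\bH$.
\item $D\in\Syl_p(J)$, and $\cF_D(J)$ is a subsystem of index prime to $p$ in
$\cF(b)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Set $\cF=\cF(b)$. By Lemma \ref{l:pol}, each $\bM_Q$ is polarized,
$\bH_Q=C^\circ_\bH(Q)$, and $C_G(Q)/M_Q$ is a $p$-group. So each block of
$M_Q$ is covered by a unique block of $C_G(Q)$.

\step1 We prove (a) by downward induction. Assume it holds for $R$, and let
$|R:Q|=p$. Let $\sigma$ be the sum of the series idempotents of $M_Q$ that
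contain blocks covered by $e_Q$. Then $\sigma$ is $R$-stable and
$e_Q\sigma=e_Q$, so $\Br_R(\sigma)e_R=e_R$. By (B), $e_t^{M_Q}$ occurs in
$\sigma$.

The labels of the blocks covered by $e_Q$ are conjugate under $C_G(Q)$.
Hence
\begin{equation}\label{e:inH}
N_G(Q,e_Q)\le N_H(Q)C_G(Q).
\end{equation}

\step2 Let $Q$ be centric. Then $f_Q$ has central defect group
$Z=Z(Q)\cap M_Q$. Choose $\chi_Q\in\cE(M_Q,t)$ in $f_Q$, with Jordan
correspondent $\lambda_Q$. By (J), $\lambda_Q$ has defect zero as a character
of $H_Q/Z$. Therefore
\begin{equation}\label{e:Op}
O_p(H_Q)\le Z(Q).
\end{equation}
Also, if $\bA$ is the product of an $F$-orbit of simple factors of $\bK_Q$,
then $\bA_{\rm sc}^F$ has a unipotent character of defect zero modulo its
center.

This excludes linear factors, and classical groups when $p=2$, since their
only unipotent block is the principal one \cite[Theorem 21.14]{CE},
\cite{En}. By the degree formulas in \cite[\S\,13.9]{Carter}, it also excludes
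${}^3D_4$ and $E_7$ when $p=2$, and $E_6^\varepsilon(q^d)$ when
$p=3\mid(q^d-\varepsilon)$. This proves (b), and shows that
\begin{equation}\label{e:center}
p\nmid|Z(\bA_{\rm sc})^F|.
\end{equation}

\step3 Let $Q$ be centric, and let $\bH_1$ be a simple factor of $\bH$. We
claim that $\bH_1$ contains at most one simple factor of $\bK_Q$ if $p\le3$,
and at most four if $p\ge5$. To see this, compute $C^\circ_{\bH_1}(Q)$ along a
subnormal series of $Q$ with quotients of order $p$.

Let $p=2$. By Step 2, only factors of exceptional type matter. The connected
centralizer of an involutory automorphism has no such factor in a classical
group, and at most one in an exceptional group.

Let $p$ be odd, and let $\bH_1$ be a nonlinear classical factor, not twisted
by triality, with natural module $V$. Then $C^\circ_{\bH_1}(Q)$ is built from
linear factors, a torus, and the classical group on $C_V(Q)$. The last group
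is normalized by a maximal torus. It has at most one simple factor unless it
has type $A_1A_1$, and $A_1$ is always linear when $p=3$.

Let $p=3$. At each stage, the argument just given applies to an inner
automorphism of a classical factor. Among the remaining automorphisms of
order $3$, the only centralizers with two simple factors of rank at least $2$
have types $A_2A_2$, $A_2^3$, $A_5A_2$ and $E_6A_2$ \cite[\S\,4.7]{GLS3}. In
these, the automorphism generates the $3$-part of the center of each factor
of type $A$. It is fixed by $F$, so those factors are linear. Thus at most
one nonlinear factor is present at each stage.

Finally, let $p\ge5$, and let $\bH_1$ be exceptional or of type $D_4$, with
root system $\Phi$. We show inductively that the derived subgroup at each
stage is a subsystem subgroup, whose root system $\Psi$ is such that
$\Z\Phi/\Z\Psi$ has no $p'$-torsion. Such a $\Psi$ is parabolic, or is $A_4A_4$
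in $E_8$, and so has at most four components. The next automorphism is
therefore inner on this subgroup. The next root system consists of the roots
in the kernel of a homomorphism $\Z\Psi\to\Z/p$, and so has the same
property. This proves the claim, and also (c).

\step4 Let $Q<R$ be centric with $|R:Q|=p$, and let $x\in R\smallsetminus Q$.
By Step 3, $x$ normalizes each simple factor of $\bK_Q$. Suppose it acts on an
$F$-orbit $\bA$ of factors as an inner automorphism. By \eqref{e:center}, it
acts as conjugation by a $p$-element $y\in\bA^F$. Then $y$ is central in
$\bH_R$, so $y\in Z(R)\le Q$ by \eqref{e:Op}. Hence $x$ centralizes $\bA$.

Thus $\bK_R=\bK_Q$ unless $x$ induces a graph automorphism on some factor.
That factor has type $E_6$ with $p=2$, or $D_4$ with $p=3$. By Step 3, it is
properly contained in a factor of $\bH$ of type $E_n$. Any other factor of
$\bH$ has type $A_1$, since $\bH$ cannot have type $E_6A_2$ when $p=3$. So
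$\bK_Q$ is simple. The fixed subgroup of $x$ has type $F_4$ or $C_4$ when
$p=2$, and $G_2$ or $A_2$ when $p=3$, where the $A_2$ is linear \cite[Table
4.7.3A]{GLS3}. Step 2 leaves only $F_4$ and $G_2$. Consequently, for each
centric $Q$,
\begin{equation}\label{e:KQ}
\bK_Q=\bK,\quad\text{or}\quad (p,\bK_Q,\bK)\text{ has type }
(2,E_6,F_4)\text{ or }(3,D_4,G_2).
\end{equation}

We next show that
\begin{equation}\label{e:Frat}
N_H(Q)\le N_H(\bK)\,H_Q.
\end{equation}
This is clear if $\bK_Q=\bK$. Otherwise, the fixed subgroups of graph
automorphisms of the given type form one conjugacy class of connected
self-normalizing subgroups of $(\bK_Q)_{\rm ad}$. By Lang's theorem, the
$F$-stable ones are conjugate under $(\bK_Q)_{\rm ad}^F$. So it suffices to
show that $H_Q$ maps onto this group.

The cokernel is a $p'$-group by \eqref{e:center}. On the other hand, $\bH_Q$
is a Levi subgroup of $\bM_Q$. Indeed, a subsystem $E_6$ is always parabolic,
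and so is a subsystem $D_4$ when $p=3$, since (P2) then excludes double
bonds. By (P1)--(P3), the component group of $Z(\bM_Q)$ is a $p$-group. The
same then holds for $Z(\bH_Q)$, so the cokernel is also a $p$-group. This
proves \eqref{e:Frat}.

\step5 Let $Q$ be centric and $g\in N_J(Q)$. We claim that $g$ fixes $e_Q$. By
(J), it suffices to show that it fixes $\lambda_Q$, which is clear if
$\bK_Q=\bK$. In the other cases of \eqref{e:KQ}, algebraic automorphisms fix
all unipotent characters except the degenerate ones of $D_4(q)$
\cite[Theorem 2.5]{Ma}. Those have degree $q^i(q^4+q^2+1)$, and do not have
$3$-defect zero. This proves the claim.

Clearly $D\le J$. By the claim for $Q=D$, each $p$-element of $N_J(D)$ lies in
$DC_J(D)$. A $p$-element $y\in C_J(D)$ fixes $f_D$. Since $e_D$ has defect
group $Z(D)$, the stabilizer of $f_D$ in $C_G(D)$ is $M_DZ(D)$. So modulo
$Z(D)$, $y$ is a $p$-element of $C_{H_D}(\bK)\le Z(H_D)$, and hence
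$y\in Z(D)$ by \eqref{e:Op}. Thus $D$ is Sylow in $N_J(D)$, and so in $J$.

Set $\cJ=\cF_D(J)$. By \eqref{e:inH}, \eqref{e:Frat} and Alperin's theorem,
every morphism of $\cF$ is induced by an element of $N_H(\bK)$. Since
$J\nsg N_H(\bK)$, the Frattini argument gives $\cF\le\gen{\cJ,\Aut(\cJ)}$. In
particular, $\cJ$-centric subgroups are $\cF$-centric, so $\cJ\le\cF$ by the
claim. The index is prime to $p$ by \cite[Lemma 2.7(b)]{OR}.
\end{proof}

\section{Components of blocks of quasisimple groups}\label{s:qs}

We can now go through the finite quasisimple groups. When determining the
factors of a block, we are free to divide by central subgroups.

\begin{Prop}\label{p:other}
Let $L$ be quasisimple with $p\nmid|Z(L)|$. Assume that $L/Z(L)$ is
alternating, sporadic, or the Tits group; or that $L$ is of Lie type in
characteristic $p$; or that $L$ is an exceptional covering group. Then all
factors of all blocks of $L$ are realizable.
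\end{Prop}

\begin{proof}
Let $b$ be a block with defect group $D$. By Proposition \ref{p:small}, we can
assume $D$ is not small.

If $L$ is $A_n$ or $2.A_n$, then by Lemmas \ref{l:comp}(b) and
\ref{l:support}, we can replace it by $\Sigma_n$ or a double cover, and assume
that $Z(D)$ has no fixed points. The centralizer of $Z(D)$ in $\Sigma_n$ is
then a product of groups $P\wr\Sigma_j$ with $P$ a nontrivial $p$-group, so it
has characteristic $p$. If $L$ is of Lie type in characteristic $p$, then $D$
is Sylow \cite[Theorem 6.18]{CE}, and $C_L(Z(D))/Z(L)$ has characteristic $p$
by the Borel--Tits theorem. In both cases, apply Lemma \ref{l:charp} and
Theorem \ref{t:OR}.

For the finitely many remaining groups, the character tables \cite{Atlas,CTL}
show that a block whose defect group is not small has maximal defect, and is
principal if $L$ is simple. (See also \cite{La} for $p=2$.) If $Z(L)\ne1$,
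then the possibilities for $L/Z(L)$ not already treated are
\[ \begin{array}{ll}
p=2: & Suz,\ Fi_{22},\ Fi_{24}';\\
p=3: & Suz,\ Fi_{22},\ Co_1,\ B,\ Sp_6(2),\ \Omega_8^+(2),\ U_6(2),\ F_4(2),\
{}^2E_6(2);\\
p=5: & Co_1,\ B.
\end{array} \]
Each of these has a $p$-central element whose centralizer has characteristic
$p$ \cite{Atlas}. So $\cF(b)=\cF_D(L)$ by Lemma \ref{l:charp}, and Theorem
\ref{t:OR} applies.
\end{proof}

For classical groups at odd primes, we record more detail for use in Section
\ref{s:real}. In the situation of Lemma \ref{l:support}(ii), set
$\bG_+=\bI(V_+)$. This is never an odd-dimensional orthogonal group. If it is
symplectic, set $\til\bG_+=\bG_+$, with the form of Example \ref{ex:pol}(c).
Otherwise, let $\til\bG_+$ be as in Example \ref{ex:pol}(a).

\begin{Prop}\label{p:classical}
Let $b$ be a block of $G=I(V)$ over $\F_q$, where $p\nmid2q$, with nonabelian
defect group $D$.
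\begin{enumerate}[\rm(a)]
\item If $G=SL_n^\varepsilon(q)$ with $p\mid(q-\varepsilon)$, then all factors
of $\cF(b)$ are realizable.
\item Otherwise, let $\til b$ be the block of $\til G_+$ determined by a block
of $C_{\til G_+}(D)$ covering $e_D^+$. Then Proposition \ref{p:main} applies
to $\til b$, with $\bK_Q=1$ for all centric $Q$. The components of $\cF(b)$
are those of the fusion system of $H$.
\end{enumerate}
Each exotic factor of $\cF(b)$ is a component as in Theorem
\ref{ThA}\textup{(b)}.
\end{Prop}

\begin{proof}
In case (a), pass to a block of $\til G$ covering $b$, using Lemma
\ref{l:comp}(b). All simple factors of $\bH$ and $\bH_D$ are linear. So
$\bK=1$ and $J=H$ in Proposition \ref{p:main}, and Theorem \ref{t:OR} applies.

In case (b), $\til b$ has defect group $D\times O_p(Z(\til G_+))$. By Lemmas
\ref{l:support} and \ref{l:comp}(b), $\cF(\til b)$ has the same components as
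$\cF(b)$. Since $Z(D)$ has odd order and no nonzero fixed vector in $V_+$, its
connected centralizer is a Levi subgroup all of whose simple factors are
linear. In particular, it is polarized. All simple factors of the groups
$\bH_Q$ are then linear as well. By Proposition \ref{p:main}(b,d), $\bK_Q=1$
for centric $Q$, and $J=H$.

The nonabelian composition factors of $H$ are classical groups over fields
$\F_{q^d}$. If one of them gives an exotic factor, then
$q^d\not\equiv\pm1\pmod p$, so $q\not\equiv\pm1\pmod p$. Its simply connected
version then has center of order prime to $p$, so the component has trivial
center.
\end{proof}

\begin{Prop}\label{p:exc}
Let $G$ be a simply connected group of Lie type over $\F_q$, where
$p\nmid q$. If $p=2$, or if $G$ is of exceptional type, then all factors of
all blocks of $G$ are realizable.
\end{Prop}

\begin{proof}
Let $b$ be a block whose defect group $D$ is not small. This excludes
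${}^2B_2$ and ${}^2G_2$; it excludes $G_2$ unless $p=3$; and it excludes $F_4$
and ${}^2F_4$ when $p\ge5$.

If $G={}^2F_4(q)$ and $p=3$, then each element of order $3$ has centralizer
$SU_3(q)$, whose nonprincipal $3$-blocks have abelian defect groups. Taking
the element in $Z(D)$, we see by Brauer's third main theorem that $b$ is
principal. So Theorem \ref{t:OR} applies.

\smallskip\noindent\textbf{Case 1: } Assume $(\bG,p)\ne(F_4,3)$. Then $\bG$ or
$\til\bG$ is polarized by Example \ref{ex:pol}. By Lemma \ref{l:comp}(b) and
Proposition \ref{p:main}, the factors of $\cF(b)$ are those of the fusion
system of $J$. They are realizable by Theorem \ref{t:OR} if $p\le3$.

If $p\ge5$, then $C_\bH(\bK)$ is normalized by a maximal torus, by Proposition
\ref{p:main}(c). So each nonabelian composition factor of its component group
is a section of the Weyl group, and has Sylow $p$-subgroups of order at most
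$p^2$. The other nonabelian composition factors of $J$ are of Lie type, of
absolute rank at most $8$. By Theorem \ref{t:OR}, none of these gives an
exotic factor.

\smallskip\noindent\textbf{Case 2: } Assume $G=F_4(q)$ and $p=3$, and let $b$
lie in the series of the $3'$-element $s$. If $s$ is not isolated, then
$\cF(b)$ is the fusion system of a block of a proper Levi subgroup
\cite[Theorem 1.1]{BDR}. The derived subgroup of the latter is a product of
classical groups, so Lemma \ref{l:comp} and Proposition \ref{p:classical}
apply. If $s=1$, then $b$ is principal, as the other unipotent blocks have
abelian defect groups \cite{En}.

So assume $s\ne1$ is isolated, and let $q\equiv\varepsilon\pmod3$. By
\cite[Theorem 1.2 and Table 2]{KM}, $q$ is odd, and $b$ is the block of a pair
$(\bT,\theta)$ with $T\cong(C_{q-\varepsilon})^4$. Set $A=O_3(T)$. Then
$C_G(A)=T$, the block of $\theta$ gives a $b$-Brauer pair on $A$, and its
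automizer is the stabilizer $W$ of $\theta$ in the Weyl group. This is the
reflection group of the system $\Phi_\theta$ of roots whose coroots are killed
by $\theta$. It has type $B_4$, $B_3A_1$ or $A_3A_1$.

Thus $|D:A|=3$, and $D/A$ lies in the Weyl group of a subsystem
$\Psi\subset\Phi_\theta$ of type $A_2$. Let $\bL$ be the Levi subgroup with
roots $\Psi$. Then $D\in\Syl_3(L)$. Also, $A$ is the only abelian subgroup of
index $3$ in $D$, and so is weakly closed.

After inverting $2$, we can identify $Y(\bT)$ with $\Z[1/2]^4$ so that
$W(\Psi)=\Sigma_3$ permutes the first three basis vectors, and the fourth is a
multiple of a coroot. Then $H^1(\Sigma_3;A)=0$ by Shapiro's lemma. Moreover,
$\bL$ is $2$-isogenous to $GL_3\times GL_1$, so each elementary abelian
$3$-subgroup of $L$ is conjugate into $A$.

Set $Z=\Omega_1(Z(D))=\gen{(1,1,1,0),(0,0,0,1)}$. Its centralizer in $W(F_4)$
is the stabilizer of $(1,1,1)\in\F_3^3$ in $W(B_3)$, which is $\Sigma_3$. So
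$C_\bG(Z)=\bL$. Since $\theta$ extends to a linear character of $L$, the block
$e_Z$ is a twist of the principal block, and $C_{\cF(b)}(Z)=\cF_D(L)$.

Let $\bG'$ be the reductive group with torus $\bT$ and root system
$\Phi_\theta$, with $F$ acting on $Y(\bT)$ as $\varepsilon q$. Identify $\bL$
with its Levi subgroup with roots $\Psi$. Then $D\in\Syl_3(G')$,
$\Aut_{G'}(A)=W$, and $C_{G'}(Z)=L$. By Lemma \ref{l:glue},
$\cF(b)=\cF_D(G')$, and Theorem \ref{t:OR} applies.
\end{proof}

Propositions \ref{p:other}--\ref{p:exc} prove all of Theorem \ref{ThA} except
its last sentence. Note here that a realizable factor is realized by a simple
group, by Theorem \ref{t:OR}.

\section{Exotic components and realizability}\label{s:real}

It remains to show that an exotic component always comes with its extension
$\cC^+$. By Lemma \ref{l:pair}(b), this is a question about invariant
extensions of Brauer characters, which we answer first.

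\begin{Lem}\label{l:rank1}
Let $\bX$ be a simply connected semisimple group over $\F_q$, with
$p\nmid q|Z(\bX)^F|$. Let $\bT$ be an $F$-stable maximal torus such that
$A=O_p(T)$ is cyclic and nontrivial, and $\bM=C_\bX(A)$ is a Levi subgroup.
Let $\theta$ be a character of $T$ of order prime to $p$, and let $W^\circ$ be
generated by the reflections in the coroots killed by $\theta$. Assume that
$W^\circ\cap W_\bM(\bT)=1$ and $p\nmid|W^{\circ F}|$.

Let $f$ be a block of $M$ containing a constituent of $R_\bT^\bM(\theta)$, and
let $u\in N_X(\bT)$ map into $W^\circ$. Then $f$ has one irreducible Brauer
character $\varphi$. It has an extension to $M\gen u$ that is fixed by every
bijective endomorphism $g$ of $\bX$ which commutes with $F$, centralizes $A$
and fixes $\varphi$.
\end{Lem}

\begin{proof}
Use tildes for the regular embedding $(\bX\times\bT_0)/Z(\bX)$, to which all
such $g$ extend. Set $Z=O_p(Z(\til X))$. Then $\til X/XZ$ is a $p'$-group and
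$O_p(\til T)=A\times Z$. Extend $\theta$ to a $p'$-character $\til\theta$ of
$\til T$. Its stabilizer in the Weyl group is $W^\circ$, as $\til\bX$ has
connected center.

So $\til\chi=\pm R_{\til\bT}^{\til\bM}(\til\theta)$ is irreducible. Its block
$\til f$ covers $f$ and has central defect group $A\times Z$. Thus $\til f$
and $f$ have unique irreducible Brauer characters $\til\varphi$ and $\varphi$.
The character $\til\chi$ occurs once in the Gelfand--Graev character of
$\til M$, which is induced from a projective character of $M$. Hence
$\til\varphi|_M$ is multiplicity free.

Let $N$ be the stabilizer of $\til f$ in $N_{\til X}(A)$. Then $u\in N$, and
$N/\til M\cong W^{\circ F}$ is a cyclic $p'$-group. So the block $c$ of
$\til X$ induced from $\til f$ has defect group $A\times Z$.

\step1 We construct an extension $\widehat\varphi$ of $\til\varphi$ to $N$
such that
\begin{equation}\label{e:canon}
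{}^g\til\varphi=\lambda\til\varphi\ \Longrightarrow\
{}^g\widehat\varphi=\lambda\widehat\varphi,
\end{equation}
for all $g$ as in the statement and all linear Brauer characters $\lambda$ of
$\til X/X$.

Let $\mu$ be a faithful character of $A$, regarded as a character of
$\til T$. Then $\til\theta\mu$ is in general position, so
$\psi=\pm R_{\til\bT}^{\til\bX}(\til\theta\mu)$ is irreducible. Let $a$
generate $A$. By the character formula, the $\til f$-part of the function
$y\mapsto\psi(ay)$ on $p$-regular elements of $\til M$ is
$\pm\sum_{n\in N/\til M}\mu(a^n)\til\varphi$. This is nonzero since
$p\nmid|N/\til M|$. So $\psi$ lies in $c$, by Brauer's second main theorem.

The Gelfand--Graev module of $\til X$ is projective and contains $\psi$ once.
Hence exactly one simple module $\Sigma$ both occurs in the reduction of
$\psi$ and has its projective cover as a summand of the Gelfand--Graev module.
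If ${}^g\til\varphi=\lambda\til\varphi$, then ${}^g(\til\bT,\til\theta)$ is
$\til M$-conjugate to $(\til\bT,\lambda\til\theta)$. Now $\psi$ has the same
reduction as $\pm R_{\til\bT}^{\til\bX}(\til\theta)$, and the Gelfand--Graev
module is fixed by $g$ and by $\lambda$. So
${}^g\Sigma\cong\lambda\otimes\Sigma$.

As a module for $\til X/Z$, $\Sigma$ lies in a block with cyclic defect group
$A$, and has vertex $A$ \cite{Kn}. Its Green correspondent for
$N_{\til X}(A)/Z$ lies in the Brauer correspondent block, and so is uniserial.
The top of this module is induced from a unique extension $\widehat\varphi$ of
$\til\varphi$ to $N$. The construction commutes with $g$ and with tensoring by
$\lambda$, so \eqref{e:canon} holds.

\step2 Let $I$ be the stabilizer of $\varphi$ in $N$, and set
$I_0=I\cap\til M$. Then $N=I\til M$. By multiplicity one, $\widehat\varphi$ is
induced from an extension $\varphi'$ of $\varphi$ to $I$.

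If $\lambda$ is trivial on $I_0X$, then it fixes $\til\varphi$. By
\eqref{e:canon} with $g=1$, it fixes $\widehat\varphi$, and hence $\varphi'$.
Since $\varphi'|_M$ is irreducible, $\lambda$ is trivial on $I$. Thus
$IX=I_0X$. Writing $u=iy$ with $i\in I$ and $y\in\til M$, we get
$y\in I_0X\cap\til M=I_0$. So $u\in I$.

Finally, if $g$ fixes $\varphi$, then ${}^g\til\varphi=\lambda\til\varphi$ for
some $\lambda$. By \eqref{e:canon}, ${}^g\varphi'=\lambda\varphi'$. Since
$M\gen u\le X$, the restriction of $\varphi'$ to $M\gen u$ is fixed by $g$.
\end{proof}

\begin{Prop}\label{p:plus}
Let $B$ be a block of $G$ that covers a $G$-stable block of the layer $E(G)$,
and set $\cF=\cF(B)$. Let $\cC$ be a component of $\cF$ over $T$ that lies in
a component $L$ of $G$, and assume $\cC/Z(\cC)$ is exotic. Then $Z(\cC)=1$, so
that $F^*(\cF)$ is a direct product over a subgroup $T\times U$. Moreover,
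$\cC^+\times\cF_U(U)\le\cF$.
\end{Prop}

\begin{proof}
Let $(S,E_S)$ be the maximal pair defining $\cF$. Apply Proposition
\ref{p:normal} and Lemma \ref{l:comp} to $L\nsg E(G)\nsg G$. This gives a
block $b$ of $L$ with maximal pair $(D,e_D)$, where $D=S\cap L$, such that
$\cC$ is a component of $\cF(b)$.

By Section \ref{s:qs}, $p\ge5$, $Z(\cC)=1$, and $L$ is a quotient of $I(V)$ by
a central $p'$-subgroup, where $I(V)$ is as in Proposition
\ref{p:classical}(b). We identify blocks and $p$-subgroups of $L$ with those
of $I(V)$. Automorphisms of $L$ are induced by bijective endomorphisms of
$\bI(V)$ commuting with $F$ \cite[\S\,2.5]{GLS3}.

\step1 We use the notation of Propositions \ref{p:main} and
\ref{p:classical}(b), and omit the central factor $O_p(Z(\til G_+))$ from
$p$-subgroups. Each simple factor of $\bH$ is a classical group on an
eigenspace of $t$, acting also on the dual eigenspace if there is one. The
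component $\cC$ comes from the product $\bH_1$ of an $F$-orbit of $d$ such
factors, where $q^d\not\equiv\pm1\pmod p$. Let
$A=A_1\times\dots\times A_w\le T$ and $m$ be as in Theorem \ref{t:OR}.

The simply connected form of $H_1$ has center of order prime to $p$. So
$D=T\times D'$, where $D'$ centralizes $\bH_1$. On the eigenspaces moved by
$\bH_1$, the group $D'$ acts by scalars of order dividing $q^d\pm1$, and hence
acts trivially. Set
\[ \bX=\bI([V,A_1]),\qquad \bM=C_\bX(A_1),\qquad R=A\times D'. \]
Then $A_2\cdots A_wD'$ centralizes $\bX$. Also, $M$ is normal in the
centralizer of $R$ in each of $G_+$, $\til G_+$, $L$ and $G$. Choose a block
$f$ of $M$ covered by $e_R^+$. It is then covered by $E_R$, and by the block
of $\til b$ at $R$.

\step2 We check the hypotheses of Lemma \ref{l:rank1}. The subgroup $R$ is
centric, so $\bH_R$ is a torus. Let $\theta$ be its character with label $t$.
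The group $\bT_1=C_\bM(t)\le\bH_R$ is a maximal torus of $\bX$, and
$O_p(T_1)=A_1$ by \eqref{e:Op}. Set $\theta_1=\theta|_{T_1}$. The series
$\cE(M_R,t)$ consists of $\pm R_{\bH_R}^{\bM_R}(\theta)$, whose restriction to
$M$ is a multiple of $R_{\bT_1}^\bM(\theta_1)$. So $f$ contains a constituent
of the latter.

Let $W_1$ be the Weyl group of $C_\bX(t)$ relative to $\bT_1$. Then
$W_1\cap W_\bM(\bT_1)=1$. The group $W_1^F$ is the automizer of $A_1$ in the
$m$-dimensional classical subgroup of $H_1$ containing it. It is cyclic of
order $m$ in the linear, unitary and symplectic cases, and of order $m/2$ in
the orthogonal case.

If $\bX$ is not symplectic, then $\theta_1$ kills $\alpha^\vee$ exactly when
$\alpha(t)=1$, so $W^\circ=W_1$. If $\bX$ is symplectic, then $\bH_1$ is not
orthogonal, and $W_1$ is the stabilizer of $\theta_1$, in which $W^\circ$ has
index at most $2$. In all cases, Lemma \ref{l:rank1} applies to some
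$u\in N_X(\bT_1)$ that induces an automorphism $\rho$ of $A_1$ of order
$m/\gcd(2,m)$.

\step3 We claim that $U$ acts on $L$ by conjugation by elements of $D'$. It
centralizes $T$, and so normalizes $L$.

Let $y\in U$ have order $p^j$ modulo the elements acting as inner-diagonal
automorphisms, and write $q=q_0^{p^j}$. A suitable power of $y$ raises
eigenvalues on $V$ to the power $q_0^2$. The nontrivial eigenvalues of a
generator of $A_1$ have the form $\zeta^{\pm q^i}$, where $\zeta$ has order
$|A_1|\ge(q^{p-1}-1)_p$. Since $y$ centralizes $A_1$, we get
$q_0^2\in\gen{q,-1}$ modulo $|A_1|$. But the $p$-part of the order of $q_0$
modulo $|A_1|$ is $p^j$ times that of $q$. So $j=0$. The group of outer
diagonal automorphisms has order prime to $p$, so $y$ acts as an inner
automorphism.

Thus $DU$ acts on $L$ as a $p$-subgroup $D_1\ge D$ of $L$. Since $Bb=B$ and
$DU\le S$, we have $\Br_{D_1}(b)=\Br_{DU}(b)\ne0$. So $D_1=D$, and $y$ acts as
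$zy'$ with $z\in Z(T)\le A$ and $y'\in D'$.

Each $\alpha\in\Aut_\cC(A)$ is induced by an element of $G$ that centralizes
$U$. This element normalizes $L$ and $A$, and centralizes $zy'$. It therefore
centralizes $z$, which is the part of $zy'$ acting on $[V,A]$. Hence
$z\in C_A(G(m,m,w))=1$, proving the claim.

\step4 Set $Q=RU$. By Step 3, $R\nsg Q$ and $Q=A_1\times Q'$, where
$Q'=A_2\cdots A_wD'U$ centralizes $X$. So $u$ normalizes $Q$, and
$[u,C_G(Q)]\le M$.

Let $\sigma\in kM$ be the sum of the $C_G(R)$-conjugates of $f$. Then
$E_R\sigma=E_R$, and $Q$ centralizes $M$. Applying $\Br_Q$ gives
$E_Q\sigma=E_Q$. After replacing $f$ and $u$ by conjugates under $C_G(R)$, we
can assume $E_Q$ covers $f$. By Lemmas \ref{l:rank1} and \ref{l:pair}(b), $u$
fixes $E_Q$. Extending $\rho$ to $A$ by the identity on the other $A_i$, we
conclude that $\rho\times\Id_U\in\Aut_\cF(A\times U)$.

By the Frattini condition for $F^*(\cF)\nsg\cF$, there is
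$\alpha\in\Aut(\cC)$ such that $\alpha\times\Id_U$ lies in $\cF$ and
$\alpha|_A\in\rho\,G(m,m,w)$. Replace $\alpha$ by its $p'$-part. By
\cite[Lemma 2.5]{OR}, $\gen{\cC,\alpha}$ is a saturated extension of $\cC$ of
index prime to $p$. Its automizer on $A$ is
$\gen\rho G(m,m,w)=G(m,\gcd(2,m),w)$. So it equals $\cC^+$, by Theorem
\ref{t:OR}(b).
\end{proof}

Taking $G=L$ in Proposition \ref{p:plus} completes the proof of Theorem
\ref{ThA}.

\begin{proof}[Proof of Theorem \ref{ThB}]
Let $B$ be a block of $G$, with fusion system $\cF$ over $S$. The reductions
of Fong and of K\"ulshammer and Puig preserve fusion systems. By these
reductions, in the form given in \cite[\S\,6]{AE}, we can assume that every
block of a normal subgroup $N$ covered by $B$ is $G$-stable, and that
$N\le Z(G)O_p(G)$ if this block is nilpotent. In particular,
$O_{p'}(G)\le Z(G)$, and $S\cap L\nleq Z(L)$ for each component $L$ of $G$.

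Let $K\nsg G$ consist of the elements that centralize $O_p(G)$ and normalize
every component of $G$. Then $C_K(E(G))$ centralizes $F^*(G)$, and so is
abelian. By the Schreier property, $K/E(G)$ is solvable.

Suppose a component of $\cF$ does not lie in $E(G)$. By Lemma
\ref{l:comp}(a), its underlying group centralizes $O_p(G)$ and $S\cap E(G)$.
So it lies in $K$, contradicting Lemma \ref{l:comp}(b). By Lemma
\ref{l:comp}(a,c), each component of $\cF$ is thus a component of a block of
some component of $G$.

Let $\cC_1,\dots,\cC_n$ be the components of $\cF$ with exotic factor. By
Proposition \ref{p:plus},
$F^*(\cF)=\cC_1\times\dots\times\cC_n\times\mathcal R$ for a subsystem
$\mathcal R$ whose factors are all realizable, and $\cF$ contains
\[ \cE=\cC_1^+\times\dots\times\cC_n^+\times\mathcal R. \]
By Theorem \ref{t:BMOR}, $\mathcal R$ is realizable, and hence so is $\cE$.

Let $P$ be the group underlying both $\cE$ and $F^*(\cF)$. The group
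$\Aut_\cF(P)$ preserves $\mathcal R$ and permutes the $\cC_i$. So it permutes
the $\cC_i^+$, which are their smallest realizable extensions of index prime
to $p$. The Frattini condition for $\cE$ follows from that for $F^*(\cF)$, and
the extension condition holds since $C_S(P)\le P$. Thus $\cE\nsg\cF$. By
Theorem \ref{t:BMOR} again, $\cF$ is realizable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CrC}]
Point (a) follows from Theorems \ref{ThB} and \ref{t:OR}(b), since every
realizable system is the fusion system of a principal block.

For (b), let $N\nsg G$, and let $b$ be a $G$-stable block of $N$. The
generalized system $\mathcal G$ is defined by pairs $(P,e)$, where $P\le G$ is
a $p$-subgroup and $e$ is a block of $C_N(P)$ with $\Br_P(b)e=e$.

Set $V=\F_p[G/N]$ and $\widehat G=V\rtimes G$. Then
$C_{\widehat G}(V)=V\times N$, so $b$ is a block of $\widehat G$. Since
$C_{\widehat G}(VP)=C_V(P)\times C_N(P)$, the map $(P,e)\mapsto(VP,e)$ is a
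$G$-equivariant isomorphism of posets onto the $b$-Brauer pairs of
$\widehat G$ that contain $V$. Hence $\mathcal G\cong\cF/V$, where $\cF$ is the
fusion system of $b$ as a block of $\widehat G$. By Theorem \ref{ThB}, $\cF$
is realized by some finite group $\Gamma$. As $V\nsg\cF$, the group
$N_\Gamma(V)/V$ realizes $\mathcal G$.
\end{proof}

\end{document}
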